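\documentclass[reqno,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\title{The classification of isolated singularities for conformally flat metrics of constant $Q$-curvature of arbitrary even order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\providecommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\R}{\mathrm{R}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\triangle}
\newcommand{\cB}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For all integers $1\leq m<n/2$, we classify the positive singular solutions of the constant $Q$-curvature equation $(-\Lap)^m u=u^{(n+2m)/(n-2m)}$ on $\RR^n\setminus\{0\}$. They are periodic in $\log\abs{x}$ after the natural rescaling, and up to dilation there is exactly one for each admissible necksize. This was previously known for $m\leq 3$. We also prove that an isolated singularity at which the metric is complete, or has non-negative scalar curvature, is either removable or asymptotic to one of these Delaunay solutions.
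\end{abstract}

\section{Introduction}
The theory of the singular Yamabe problem rests on a complete description of its isolated singularities. By a theorem of Caffarelli, Gidas and Spruck \cite{CGS}, a conformal metric of constant positive scalar curvature on $\RR^n\setminus\{0\}$ which is singular at the origin is rotationally symmetric. The equation then becomes a second order ODE, and its phase portrait shows that the metric is either a cylinder or a periodic chain of bulges and necks. These are the Fowler or Delaunay metrics. They are parametrised by the size of their necks, and every non-removable isolated singularity of a local solution is asymptotic to one of them \cite{CGS,KMPS}.\\

The $Q$-curvature of order $2m$ gives rise to a higher order version of this problem. Throughout the article, $m\geq 1$ and $n>2m$ are integers, and
\begin{equation*}
a:=\frac{n-2m}{2},\qquad p:=\frac{n+2m}{n-2m}.
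\end{equation*}
Up to scaling, a metric $g=u^{2/a}\abs{dx}^2$ has constant positive $Q$-curvature of order $2m$ precisely if
\begin{equation}\label{eq.PDE}
(-\Lap)^m u=u^p,\qquad u>0.
\end{equation}
Solutions of \eqref{eq.PDE} are always assumed to be smooth on their domain. For a radial function $u(x)=\abs{x}^{-a}v(t)$, where $t=-\log\abs{x}$, the equation reads
\begin{equation}\label{eq.ODE}
Lv=v^p,\qquad L:=P\Big(\frac{d}{dt}\Big),\qquad P(\lambda):=\prod_{j=0}^{m-1}\big((a+2j)^2-\lambda^2\big).
\end{equation}
The cylinder corresponds to the constant solution $\eps_*:=P(0)^{1/(p-1)}$. For general $m$, the following is known about isolated singularities. We write $B_r$ for the ball $B_r(0)$ and $\bar u(r)$ for the average of $u$ over $\partial B_r$.

\begin{thm}[Jin-Xiong \cite{JX}, Theorem 1.1]\label{thm.JX}
Let $u$ solve \eqref{eq.PDE} on $B_1\setminus\{0\}$ and assume that
\begin{equation}\label{eq.signs}
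(-\Lap)^k u\geq 0,\qquad k=1,\ldots,m-1.
\end{equation}
Then either the singularity at the origin is removable, or there is $C>0$ such that, as $x\to0$,
\begin{equation*}
C^{-1}\abs{x}^{-a}\leq u(x)\leq C\abs{x}^{-a}\qquad\text{and}\qquad u(x)=\bar u(\abs{x})\big(1+O(\abs{x})\big).
\end{equation*}
\end{thm}

This theorem does not identify the radial profile. To do so, one has to find all bounded positive solutions of \eqref{eq.ODE}, a Hamiltonian system with $m$ degrees of freedom, for which quasi-periodic or chaotic orbits are not excluded by any general principle. Frank and K\"onig \cite{FK} proved that the Delaunay picture persists for $m=2$, and Andrade and Wei \cite{AW} treated $m=3$. The conjecture that it persists for every $m$ has, to our knowledge, remained open. Our first result confirms it.

\begin{thm}\label{thm.global}
Let $1\leq m<n/2$.
\begin{itemize}
\item[i)] For each $\eps\in(0,\eps_*]$, there is exactly one bounded positive solution $v_\eps$ of \eqref{eq.ODE} on $\RR$ with $v_\eps(0)=\eps$ and $v_\eps'(0)=0$. If $\eps<\eps_*$, then $v_\eps$ is even and periodic, has minimum $\eps$, and has exactly two critical points in each minimal period. Both $v_\eps$ and its minimal period $T_\eps$ depend smoothly on $\eps\in(0,\eps_*)$.
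\item[ii)] If $u$ solves \eqref{eq.PDE} on $\RR^n\setminus\{0\}$ and is unbounded near the origin, then there are $\eps\in(0,\eps_*]$ and $\tau\in\RR$ such that
\begin{equation*}
u(x)=\abs{x}^{-a}\,v_\eps(\tau-\log\abs{x}).
\end{equation*}
\end{itemize}
\end{thm}

We call the functions in ii) \emph{Delaunay solutions} and $\eps$ their \emph{necksize}. The solutions that are smooth across the origin describe round spheres, by the work of Lin \cite{Lin} and Wei-Xu \cite{WX}. Our second result shows that the Delaunay solutions are the models for local singularities. It also replaces the $m-1$ inequalities \eqref{eq.signs} by a single geometric assumption.

\begin{thm}\label{thm.local}
Let $u$ solve \eqref{eq.PDE} on $B_1\setminus\{0\}$, let $g=u^{2/a}\abs{dx}^2$, and assume that one of the following holds:
\begin{itemize}
\item[a)] the scalar curvature $\R_g$ is non-negative near the origin;
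\item[b)] $g$ is complete at the origin;
\item[c)] $\limsup_{r\to0}\bar u(r)>0$.
\end{itemize}
Then either $u$ extends to a smooth positive function on $B_1$, or there are $\eps\in(0,\eps_*]$ and $\tau\in\RR$ such that
\begin{equation}\label{eq.asymp}
u(x)=\abs{x}^{-a}\,v_\eps(\tau-\log\abs{x})\big(1+O(\abs{x}^{\beta})\big)\qquad\text{as }x\to0,
\end{equation}
where $\beta>0$ depends only on $n$ and $m$.
\end{thm}

\begin{rem}\label{rem.cone}
For $m\geq2$, the conclusion fails if no assumption is made at the origin. The radial initial value problem for $(-\Lap)^m u=\abs{u}^p$ has a local $C^{2m}$ solution with $u(x)=\abs{x}^2+o(\abs{x}^2)$. It solves \eqref{eq.PDE} on a small punctured ball, and the metric $g=(1+o(1))\abs{x}^{4/a}\abs{dx}^2$ has a cone point of finite volume.
\end{rem}

For globally defined metrics, no such assumption is needed.

\begin{cor}\label{cor.sphere}
Let $g$ have constant positive $Q$-curvature of order $2m$, normalised as in \eqref{eq.PDE}.
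\begin{itemize}
\item[i)] If $g$ is conformal to the round metric on $\Sph^n\setminus\Sigma$, where $\Sigma$ is finite, then at each point of $\Sigma$ it either extends smoothly or has a complete end of the form \eqref{eq.asymp}.
\item[ii)] If $g$ is conformal to the product metric on $(\RR/T\ZZ)\times\Sph^{n-1}$, then $g=v_\eps(t+\tau)^{2/a}(dt^2+g_{\Sph^{n-1}})$, where either $\eps=\eps_*$ or $T$ is a multiple of $T_\eps$.
\end{itemize}
\end{cor}

Let us explain how these statements relate to earlier work. The rotational symmetry in Theorem \ref{thm.global} is not new, see \cite{Lin,CLO,JX}. Some periodic solutions were also known to exist, by \cite{GHWW} for $m=2$ and by \cite{JX} in general. What is new for $m\geq4$ is that every singular solution is periodic, that every necksize occurs, and that the necksize determines the solution. For $m=2$, convergence to a Delaunay solution under the assumption \eqref{eq.signs} is known, together with a further term in the expansion, see \cite{JX,Ra}. We do not study such terms here. Neither do we treat fractional orders, for which we refer to \cite{ADORW}.\\

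Our strategy is adapted from the work of Buzano and Nguyen \cite{BN} on the critical order $2m=n$. They compare the conformal factor with the potential of its own $Q$-curvature, and control the polyharmonic difference by spherical averaging and the sign of the scalar curvature. The geometry of the singularity is then read off from the averaged, rotationally symmetric metric. Below the critical order, the first two steps allow us to dispense with \eqref{eq.signs}. The last step becomes the main difficulty, because the averaged metric oscillates instead of approaching a cone.\\

We overcome it by showing that a bounded solution of \eqref{eq.ODE} is determined by just two of its $2m$ initial values. For $m=2$, this is a lemma of van den Berg \cite{vdB}, building on \cite{BCT}, and it is the main tool in \cite{FK}. For general $m$, we count sign changes in the manner of Budan and Fourier. This count is classical in oscillation theory \cite{El} and is the discrete Lyapunov function of Mallet-Paret and Smith \cite{MS}. The principle that such a count orders solutions by their growth is also well known, see e.g.~\cite{CLM}. We combine it with the self-adjointness of $L$, which forces the count to be exactly $m$ for every bounded solution.\\

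The article is organised as follows. Section \ref{sect.est} contains the linear estimate on which everything depends. In Section \ref{sect.symm}, we use it to classify the bounded solutions of \eqref{eq.ODE}. In Section \ref{sect.normal}, we represent global solutions as potentials and finish the proof of Theorem \ref{thm.global}. Theorem \ref{thm.local} is proved in Section \ref{sect.local}, which is the only place where Theorem \ref{thm.JX} is applied. Corollary \ref{cor.sphere} follows in Section \ref{sect.several}.


\section{Some Oscillation Estimates}\label{sect.est}

We fix $A>0$ and study the linear equation
\begin{equation}\label{eq.lin}
Lz=qz,\qquad q\text{ measurable},\quad 0\leq q\leq A.
\end{equation}
Extending $q$ by zero if necessary, we regard all solutions as defined on $\RR$. We denote by $Jz:=(z,z',\ldots,z^{(2m-1)})$ the jet of $z$. This section is devoted to the following estimate.

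\begin{prop}\label{prop.key}
There are $C,\delta>0$, depending only on $n$, $m$ and $A$, such that every solution of \eqref{eq.lin} satisfies, for all $T>0$,
\begin{equation}\label{eq.key}
\abs{Jz(0)}\leq C\big(\abs{z(0)}+\abs{z'(0)}\big)+Ce^{-\delta T}\max_{[-T,T]}\abs{Jz}.
\end{equation}
In particular, if $Jz$ grows at most polynomially and $z$ has a double zero, then $z\equiv0$.
\end{prop}

We first write \eqref{eq.lin} as a cyclic system. The polynomial $P$ has $2m$ simple real roots, so we can fix $\kappa>0$ for which the same is true of $P+\kappa$. Thus
\begin{equation*}
P(\lambda)+\kappa=(-1)^m\prod_{i=0}^{2m-1}(\lambda-c_i),\qquad c_i\in\RR.
\end{equation*}
Set $x_0:=z$ and $x_{i+1}:=x_i'-c_ix_i$ for $0\leq i\leq 2m-2$. The vector $x=(x_0,\ldots,x_{2m-1})$ is obtained from $Jz$ by a fixed invertible matrix. We extend its coordinates to all $i\in\ZZ$ by $x_{i+2m}:=(-1)^mx_i$. Then \eqref{eq.lin} is equivalent to
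\begin{equation}\label{eq.cyclic}
x_i'=c_ix_i+b_ix_{i+1},\qquad i\in\ZZ,
\end{equation}
where $b_i$ and $c_i$ are $2m$-periodic in $i$, $b_0=\ldots=b_{2m-2}=1$ and $b_{2m-1}=q+\kappa\geq\kappa$.\\

We call a vector \emph{regular} if none of its coordinates vanishes, and in this case we define
\begin{equation*}
N(x):=\#\{0\leq i\leq 2m-1 : x_ix_{i+1}<0\}.
\end{equation*}
Since $x_{2m}=(-1)^mx_0$, we always have
\begin{equation}\label{eq.parity}
N(x)\equiv m \pmod 2.
\end{equation}
A time $t$ is called regular for a solution $x$ if $x(t)$ is regular. All statements about $N$ along a solution refer to its regular times.

\begin{lemma}\label{lemma.count}
Let $x$ be a non-trivial solution of \eqref{eq.cyclic} and let $t_0\in\RR$.
\begin{itemize}
\item[i)] The non-regular times are isolated, and $N(x(t))$ is non-increasing.
\item[ii)] If $N(x(t))$ does not drop at $t_0$, then $N$ is constant on the regular vectors in a neighbourhood of $x(t_0)$.
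\item[iii)] If $k$ consecutive coordinates of $x(t_0)$ vanish, then $N(x(t))\geq k$ for $t<t_0$. If $k\geq2$, then $N(x(t))$ drops at $t_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a block $x_i,\ldots,x_j$ whose two outer entries are non-zero at $t_0$ and whose $k=j-i-1\geq1$ inner entries vanish at $t_0$. For an inner index $l$, we have
\begin{equation*}
x_l(t)=\int_{t_0}^t e^{c_l(t-s)}\,b_l(s)\,x_{l+1}(s)\,ds.
\end{equation*}
By induction, for $1\leq l\leq k$ and $t\neq t_0$ close to $t_0$, the entry $x_{j-l}(t)$ is non-zero and has the sign of $(t-t_0)^l x_j(t_0)$. Hence the block has at least $k$ sign changes just before $t_0$. Just after $t_0$, it has one sign change if $x_ix_j<0$, and none otherwise. Its contribution to $N$ therefore drops, unless $k=1$ and $x_ix_j<0$. In this exceptional case, the block contributes exactly one sign change for every regular vector close to $x(t_0)$. Adding up over the blocks in one period gives all three statements.
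\end{proof}

We will repeatedly use the following compactness property. Suppose that $x^k$ are solutions with coefficients $q_k$ and that $x^k(0)$ is bounded. Along a subsequence, $q_k$ converges weakly-$*$ in $L^\infty$ to some $q$ with $0\leq q\leq A$. By Gronwall's inequality and the Arzel\`a-Ascoli theorem, we may also assume that $x^k$ converges locally uniformly to a solution $x$ with coefficient $q$. If $t$ is regular for $x$, then $N(x^k(t))=N(x(t))$ for large $k$. In particular, upper and lower bounds on $N$ pass to the limit.

\begin{lemma}\label{lemma.growth}
There is $T_0>0$, depending only on $n$, $m$ and $A$, with the following property. If $x$ is a non-trivial solution with $N(x(t))\leq m-2$ for $t>0$, then
\begin{equation}\label{eq.doubling}
\max_{[0,T]}\abs{x}\geq 2^{\lfloor T/T_0\rfloor}\abs{x(0)}\qquad\text{for all }T\geq0.
\end{equation}
If instead $N(x(t))\geq m+2$ for $t<0$, the same inequality holds with the maximum taken over $[-T,0]$.
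\end{lemma}

\begin{proof}
The functions $\tilde x_i(t)=(-1)^ix_i(-t)$ solve \eqref{eq.cyclic} with $-c_i$ in place of $c_i$ and $q(-t)$ in place of $q(t)$. As $P$ is even, the $-c_i$ are another enumeration of the roots of $P+\kappa$. Moreover, $N(\tilde x(t))=2m-N(x(-t))$. It therefore suffices to prove the first statement, in which necessarily $m\geq2$. We begin by showing that $\abs{x(t)}\to\infty$ as $t\to\infty$. For this we compare $x$ with other solutions for the same coefficient $q$.

\begin{claim}\label{claim1}
There is a space $\mathcal Y$ of solutions, of dimension $m+1$, such that $N(y(t))\geq m$ on $\RR$ for every non-trivial $y\in\mathcal Y$.
\end{claim}
\begin{proof}
The solutions with $y_1(T)=\ldots=y_{m-1}(T)=0$ form a space $\mathcal Y_T$ of dimension $m+1$. By Lemma \ref{lemma.count} iii), its non-trivial elements satisfy $N\geq m-1$ for $t<T$, and hence $N\geq m$ by \eqref{eq.parity}. Let $\mathcal Y$ be a limit of $\mathcal Y_{T_k}$ in the Grassmannian of the solution space, for some sequence $T_k\to\infty$.
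\end{proof}

\begin{claim}\label{claim2}
Every $y\in\mathcal Y$ satisfies $\abs{y(t)}/\abs{x(t)}\to0$ as $t\to\infty$.
\end{claim}
\begin{proof}
Otherwise, there are $t_k\to\infty$ for which $\abs{x(t_k)}/\abs{y(t_k)}$ is bounded. Along a subsequence,
\begin{equation*}
\frac{x(t_k+\cdot)}{\abs{y(t_k)}}\to X,\qquad \frac{y(t_k+\cdot)}{\abs{y(t_k)}}\to Y,
\end{equation*}
where $X$ and $Y$ solve the same limiting system and $Y\neq0$. Fix a regular time $s>0$ of $x$. For small $\abs{\eta}$, we have $N(x+\eta y)\leq m-2$ at time $s$, and thus at all later times. Replacing $x$ by $x+\eta y$ and $X$ by $X+\eta Y$ for the rest of this argument, we may assume that $X\neq0$. Then
\begin{equation}\label{eq.XY}
N(X)\leq m-2\quad\text{and}\quad N(Y)\geq m\qquad\text{on }\RR,
\end{equation}
so $X$ and $Y$ are linearly independent.\\

Let $\alpha\in\RR^2\setminus\{0\}$. The integer $N(\alpha_1x+\alpha_2y)$ is non-increasing in time, hence eventually equal to a constant $N_\alpha$. It follows that $N(\alpha_1X+\alpha_2Y)=N_\alpha$ on all of $\RR$. By Lemma \ref{lemma.count} ii), $N$ equals $N_\alpha$ on all regular vectors close to $\alpha_1X(0)+\alpha_2Y(0)$. If $\alpha'$ is close to $\alpha$, we can evaluate $\alpha_1'X+\alpha_2'Y$ at a regular time close to $0$ and obtain $N_{\alpha'}=N_\alpha$. Thus $N_\alpha$ is locally constant on the connected set $\RR^2\setminus\{0\}$. This contradicts \eqref{eq.XY}.
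\end{proof}

Now we use that $L$ is self-adjoint. Writing $P(\lambda)=\sum_{k=0}^m l_k\lambda^{2k}$, we set
\begin{equation*}
\Omega(Jz_1,Jz_2):=\sum_{k=1}^m l_k\sum_{i=0}^{2k-1}(-1)^i\,z_1^{(2k-1-i)}z_2^{(i)}.
\end{equation*}
This is a skew-symmetric form on $\RR^{2m}$. It is non-degenerate, because its matrix is anti-triangular with entries $\pm1$ on the anti-diagonal. Moreover,
\begin{equation*}
\frac{d}{dt}\,\Omega(Jz_1,Jz_2)=z_2Lz_1-z_1Lz_2,
\end{equation*}
so $\Omega$ is constant along any pair of solutions of \eqref{eq.lin}. An isotropic subspace has dimension at most $m$. By Claim \ref{claim1}, there are therefore $y,\tilde y\in\mathcal Y$ on which $\Omega$ takes the value $1$. Claim \ref{claim2} then yields
\begin{equation*}
1\leq C\abs{y(t)}\abs{\tilde y(t)}=o\big(\abs{x(t)}^2\big),
\end{equation*}
and so $\abs{x(t)}\to\infty$.\\

It remains to make this uniform. There is $T_0$ such that $\max_{[0,T_0]}\abs{x}\geq2\abs{x(0)}$ for all $q$ and all $x$ as in the lemma. If not, compactness would produce a solution with $\abs{x(0)}=1$ for which $\abs{x}\leq2$ and $N\leq m-2$ on $(0,\infty)$, and we have just excluded this. The hypothesis on $N$ is preserved when the initial time is moved forward, so \eqref{eq.doubling} follows by iteration.
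\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.key}]
There is $c>0$ such that $N$ is non-constant on $(-1,1)$ for every non-trivial solution with
\begin{equation}\label{eq.almostdouble}
\abs{x_0(0)}+\abs{x_1(0)}\leq c\,\abs{x(0)}.
\end{equation}
Otherwise, compactness would give a non-trivial solution with $x_0(0)=x_1(0)=0$ and with $N$ constant on $(-1,1)$, contradicting Lemma \ref{lemma.count} iii).\\

If \eqref{eq.almostdouble} fails, or if $T\leq1$, then \eqref{eq.key} is clear. In the remaining case, \eqref{eq.parity} and the monotonicity of $N$ show that $N\leq m-2$ for $t>1$ or $N\geq m+2$ for $t<-1$. By Gronwall's inequality, $\abs{x(\pm1)}\geq C^{-1}\abs{x(0)}$. Lemma \ref{lemma.growth} thus gives
\begin{equation*}
\max_{[-T,T]}\abs{x}\geq C^{-1}\,2^{\lfloor (T-1)/T_0\rfloor}\abs{x(0)},
\end{equation*}
which implies \eqref{eq.key}. The last assertion follows by translating the double zero to $t=0$ and letting $T\to\infty$.
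\end{proof}


\section{Rotationally Symmetric Solutions}\label{sect.symm}

Let $\cB$ be the set of bounded non-negative solutions of \eqref{eq.ODE} on $\RR$. In this section, we determine $\cB$ and prove the first part of Theorem \ref{thm.global}. We will use the standard interpolation fact that bounds for $z$ and $Lz$ on a half-line imply a bound for $Jz$.

\begin{lemma}\label{lemma.basic}
There is $A_0=A_0(n,m)$ such that every $v\in\cB\setminus\{0\}$ satisfies $0<v\leq A_0$. In particular, $\cB$ is compact in $C^{2m}_{\mathrm{loc}}(\RR)$. Furthermore,
\begin{itemize}
\item[i)] if $v\in\cB$ is periodic and non-constant, then $\min v<\eps_*<\max v$;
\item[ii)] if $v\in\cB$ tends to zero as $t\to\pm\infty$, then $v(t)\leq Ce^{-a\abs{t}}$.
\end{itemize}
\end{lemma}

\begin{proof}
The Green's function of $L$ is $K=k_0*\cdots*k_{m-1}$, where $k_j(t)=\frac{1}{2(a+2j)}e^{-(a+2j)\abs{t}}$. It is positive and has integral $1/P(0)=\eps_*^{1-p}$. From $k_0(t+s)\leq e^{a\abs{s}}k_0(t)$, we get
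\begin{equation*}
K(t+s)\leq e^{a\abs{s}}K(t),\qquad K(t)\leq Ce^{-a\abs{t}}.
\end{equation*}
As $Lz=0$ has no non-trivial bounded solutions, every $v\in\cB$ satisfies
\begin{equation}\label{eq.conv}
v=K*v^p.
\end{equation}
Thus $v>0$ unless $v\equiv0$, and $v(t-s)\geq e^{-a\abs{s}}v(t)$. Inserting the last inequality into \eqref{eq.conv} gives $v(t)\geq c\,v(t)^p$, which is the uniform upper bound. Evaluating \eqref{eq.conv} at a minimum and at a maximum gives i).\\

For ii), fix $b\in(a/p,a)$ and let $\rho_R(t)=\min\{e^{b\abs{t}},R\}$. Since $\rho_R(t)\leq e^{b\abs{t-s}}\rho_R(s)$ and $v^{p-1}$ is small outside a compact set, \eqref{eq.conv} yields
\begin{equation*}
\sup(\rho_Rv)\leq C\sup(\rho_Rv^p)\leq C'+\tfrac12\sup(\rho_Rv),
\end{equation*}
with $C'$ independent of $R$. Hence $v\leq Ce^{-b\abs{t}}$. Using \eqref{eq.conv} once more, we find $v(t)\leq Ce^{-a\abs{t}}\int e^{a\abs{s}}v(s)^p\,ds$, and the integral is finite because $bp>a$.
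\end{proof}

The next lemma says that $\cB$ behaves like the solution set of a second order equation. We call $t\mapsto(v(t),v'(t))\in\RR^2$ the \emph{phase curve} of $v$.

\begin{lemma}\label{lemma.planar}
All $v,w\in\cB$ satisfy
\begin{equation}\label{eq.planar}
\abs{Jv(0)-Jw(0)}\leq C\big(\abs{v(0)-w(0)}+\abs{v'(0)-w'(0)}\big),
\end{equation}
with $C=C(n,m)$. Consequently, two elements of $\cB$ whose phase curves meet are translates of each other. If $v\in\cB$ is non-constant and $v'(t_0)=0$, then $v$ is even about $t_0$ and $v''(t_0)\neq0$.
\end{lemma}

\begin{proof}
The difference $z=v-w$ has bounded jet and solves \eqref{eq.lin} with
\begin{equation*}
q=p\int_0^1\big(sv+(1-s)w\big)^{p-1}ds\in[0,pA_0^{p-1}].
\end{equation*}
Letting $T\to\infty$ in \eqref{eq.key} gives \eqref{eq.planar}. The evenness follows by comparing $v(t_0+t)$ with $v(t_0-t)$. Finally, $v'$ is a bounded non-trivial solution of \eqref{eq.lin} with $q=pv^{p-1}$, so it has no double zero.
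\end{proof}

Suppose that $v\in\cB$ is non-constant and has at least two critical points. They are isolated, and reflecting at two consecutive ones shows that $v$ is periodic, with one minimum and one maximum in each minimal period. Its minimum $\eps$ lies in $(0,\eps_*)$ and determines $v$ up to translation. We denote by $v_\eps$ the translate with $v_\eps(0)=\eps$, by $T_\eps$ its minimal period, and by $E\subseteq(0,\eps_*)$ the set of values $\eps$ arising in this way.\\

The phase curve $\Gamma_\eps$ of $v_\eps$ consists of a graph over $[\eps,\max v_\eps]$ and its mirror image. It is therefore a Jordan curve, and its interior contains $(\eps,\eps_*]\times\{0\}$. We also put $v_{\eps_*}:\equiv\eps_*$ and $\Gamma_{\eps_*}:=\{(\eps_*,0)\}$.

\begin{prop}\label{prop.family}
We have $E=(0,\eps_*)$, and $v_\eps$ and $T_\eps$ depend smoothly on $\eps\in E$. As $\eps\to\eps_*$, the curves $\Gamma_\eps$ shrink to $\Gamma_{\eps_*}$ and $T_\eps$ has a finite limit. Every $v\in\cB$ is either a translate of some $v_\eps$ with $\eps\in(0,\eps_*]$, or tends to zero as $t\to\pm\infty$.
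\end{prop}

\begin{proof}
Let $C^k_e$ be the space of even $2\pi$-periodic functions of class $C^k$. For positive $\varphi\in C^{2m}_e$ and $\xi>0$, define
\begin{equation*}
F(\varphi,\xi):=P\Big(\xi\frac{d}{d\theta}\Big)\varphi-\varphi^p\in C^0_e.
\end{equation*}
Then $F(\varphi,\xi)=0$ if and only if $t\mapsto\varphi(\xi t)$ solves \eqref{eq.ODE}. The derivative $D_\varphi F$ is a Fredholm operator of index zero.\\

\emph{Step 1: small oscillations.} We have $F(\eps_*,\xi)=0$ for all $\xi$, and $D_\varphi F(\eps_*,\xi)$ multiplies $\cos k\theta$ by $P(ik\xi)-pP(0)$. The function $\xi\mapsto P(i\xi)$ has positive derivative for $\xi>0$ and takes the value $pP(0)$ at a unique $\xi_*>0$. At $\xi=\xi_*$, the kernel is thus spanned by $\cos\theta$, and the corresponding eigenvalue crosses zero transversally. The theorem on bifurcation from a simple eigenvalue \cite{CR} provides a continuous curve of zeros of $F$ of the form
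\begin{equation*}
\varphi_s=\eps_*-s\cos\theta+o(s)\quad\text{in }C^{2m}_e,\qquad \xi_s=\xi_*+o(1),\qquad\text{as }s\to0.
\end{equation*}
Hence $E$ contains all $\eps<\eps_*$ close to $\eps_*$. Moreover, $\Gamma_\eps$ shrinks to $\Gamma_{\eps_*}$ and $T_\eps\to2\pi/\xi_*$ as $\eps\to\eps_*$.\\

\emph{Step 2: non-periodic solutions.} Let $v\in\cB$ have at most one critical point. Then $v$ has limits at $\pm\infty$. By compactness, these limits are constant solutions and $v'\to0$. If one of the limits were $\eps_*$, the phase curve of $v$ would contain points both inside and outside $\Gamma_\eps$ for $\eps$ close to $\eps_*$. It would then meet $\Gamma_\eps$, and $v$ would be periodic by Lemma \ref{lemma.planar}. So both limits are zero, which proves the last statement of the proposition.\\

\emph{Step 3: $E$ is closed in $(0,\eps_*)$.} Let $\eps_k\in E$ converge to $\eps\in(0,\eps_*)$. A subsequence of $v_{\eps_k}$ converges to some $v\in\cB$ with $\min v=v(0)=\eps$. This function is non-constant and does not tend to zero, so $\eps\in E$ by Step 2.\\

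\emph{Step 4: $E$ is open.} Let $\eps\in E$ and write $v_\eps(t)=\varphi(\xi t)$ with $\xi=2\pi/T_\eps$. The derivative of the map $(\varphi,\xi)\mapsto(F(\varphi,\xi),\varphi(0))$ at this point is Fredholm of index zero. Let $(\psi,\zeta)$ belong to its kernel. Differentiating $(\varphi+s\psi)((\xi+s\zeta)t)$ at $s=0$, we see that
\begin{equation*}
z(t):=\psi(\xi t)+\zeta\,t\,\varphi'(\xi t)
\end{equation*}
solves $Lz=pv_\eps^{p-1}z$. It is even, satisfies $z(0)=\psi(0)=0$, and its jet grows at most linearly. Proposition \ref{prop.key} gives $z\equiv0$. As $t\varphi'(\xi t)$ is unbounded, this forces $\zeta=0$, and then $\psi=0$.\\

By the inverse function theorem, there are zeros $(\varphi_{\eps'},\xi_{\eps'})$ of $F$ with $\varphi_{\eps'}(0)=\eps'$, depending smoothly on $\eps'$ near $\eps$. Like $\varphi$, the functions $\varphi_{\eps'}$ have exactly two critical points modulo $2\pi$, with the minimum at $0$. Thus $\eps'\in E$, $v_{\eps'}(t)=\varphi_{\eps'}(\xi_{\eps'}t)$ and $T_{\eps'}=2\pi/\xi_{\eps'}$. Being non-empty, open and closed, $E$ is all of $(0,\eps_*)$.
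\end{proof}

Together with Lemma \ref{lemma.planar}, this proves Theorem \ref{thm.global} i). We record one more consequence for use in Section \ref{sect.local}.

\begin{cor}\label{cor.disc}
Let $\eps_0\in(0,\eps_*)$. The interior of the Jordan curve $\Gamma_{\eps_0}$ is the union of the $\Gamma_\eps$ with $\eps_0<\eps\leq\eps_*$.
\end{cor}

\begin{proof}
Each such $\Gamma_\eps$ is connected, is disjoint from $\Gamma_{\eps_0}$, and contains the interior point $(\eps,0)$. Conversely, these curves form a homotopy from $\Gamma_{\eps_0}$ to a point. Such a homotopy passes through every point around which $\Gamma_{\eps_0}$ has non-zero winding number.
\end{proof}


\section{Normal Solutions}\label{sect.normal}

Let $G(x)=\gamma\abs{x}^{2m-n}$, with $\gamma=\gamma(n,m)>0$, be the fundamental solution of $(-\Lap)^m$. For $0\leq k\leq m-1$, the function $(-\Lap)^kG$ is a positive multiple of $\abs{x}^{2m-2k-n}$. In analogy with the normal metrics of the critical case \cite{BN}, we call a solution of \eqref{eq.PDE} \emph{normal} if $u=G*u^p$. In this section, we show that global solutions are normal and radial. The arguments are standard, see \cite{CDM} for the test function method and \cite{CLO,Li} for reflection methods in integral form. We include them for completeness.

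\begin{lemma}\label{lemma.normal}
Let $U\subseteq\RR^n$ be open, let $\Sigma\subset U$ be finite, and let $u$ solve \eqref{eq.PDE} on $U\setminus\Sigma$. Then $u\in L^p_{\mathrm{loc}}(U)$, and $(-\Lap)^mu=u^p$ holds on $U$ in the sense of distributions. If $U=\RR^n$, then $u$ is normal.
\end{lemma}

\begin{proof}
The conjugate exponent $p'=\frac{n+2m}{4m}$ satisfies $n-2mp'=a>0$. For a cut-off function $0\leq\eta\leq1$, put $D(\eta)=\sum_{j=1}^{2m}\abs{\nabla^j\eta}^{2m/j}$. Then
\begin{equation*}
\abs{\Lap^m(\eta^n)}\leq C\eta^{n-2m}D(\eta)\leq C\eta^{n/p}D(\eta).
\end{equation*}
If $\eta$ is compactly supported in $U\setminus\Sigma$, testing the equation with $\eta^n$ and applying H\"older's inequality gives
\begin{equation}\label{eq.test}
\int u^p\eta^n\,dx\leq C\int D(\eta)^{p'}dx.
\end{equation}
Cutting off at distance $r$ from $\Sigma$ contributes $O(r^a)$ to the right hand side, so $u\in L^p_{\mathrm{loc}}(U)$. Cutting off an arbitrary test function in the same way changes the weak formulation by an error of order $r^{n/p'-2m}+o(1)$, which tends to zero. The equation therefore holds across $\Sigma$.\\

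If $U=\RR^n$, we may now use \eqref{eq.test} with a standard cut-off function for $B_R$ and obtain $\int_{B_R}u^p\,dx\leq CR^a$. Since $n-a=ap$, the average of $u$ over $B_R$ is $O(R^{-a})$. The average of $G(\cdot-y)$ over $B_R$ is at most $C(R+\abs{y})^{-2a}$. Summing over dyadic annuli, we see that the average of $G*u^p$ over $B_R$ is $O(R^{-a})$ as well. Hence $h=u-G*u^p$ is an entire polyharmonic function for which the averages of $\abs{h}$ over $B_R$ tend to zero. Interior estimates give $h\equiv0$.
\end{proof}

For a ball $B=B_\lambda(x_0)$, we denote the inversion and the Kelvin transform by
\begin{equation*}
x^*:=x_0+\lambda^2\frac{x-x_0}{\abs{x-x_0}^2},\qquad u_B(x):=\Big(\frac{\lambda}{\abs{x-x_0}}\Big)^{2a}u(x^*).
\end{equation*}
The Kelvin transform preserves \eqref{eq.PDE}. From $\abs{x^*-y^*}=\lambda^2\abs{x-y}/(\abs{x-x_0}\abs{y-x_0})$, we obtain, for $f\geq0$,
\begin{equation}\label{eq.kelvin}
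(G*f)_B=G*f^B,\qquad f^B(y):=\Big(\frac{\lambda}{\abs{y-x_0}}\Big)^{n+2m}f(y^*).
\end{equation}

\begin{lemma}\label{lemma.radial}
Let $u$ solve \eqref{eq.PDE} on $\RR^n\setminus\{0\}$ and be unbounded near the origin. Then $u$ is radial and $u(x)\leq C\abs{x}^{-a}$.
\end{lemma}

\begin{proof}
Fix $x_0\neq0$ and let $B=B_\lambda(x_0)$ with $0<\lambda<\abs{x_0}$. Note that $(u^p)^B=u_B^p$. By normality and \eqref{eq.kelvin}, all $x\in B\setminus\{x_0,0^*\}$ satisfy
\begin{equation}\label{eq.reflect}
u_B(x)-u(x)=\int_B k(x,y)\big(u_B^p-u^p\big)(y)\,dy,
\end{equation}
where $k(x,y)=G(x-y)-(\lambda/\abs{x-x_0})^{2a}G(x^*-y)$. We have $0<k(x,y)\leq G(x-y)$ on $B\times B$, because
\begin{equation*}
\lambda^{-2}\abs{x-x_0}^2\abs{x^*-y}^2-\abs{x-y}^2=\lambda^{-2}\big(\lambda^2-\abs{x-x_0}^2\big)\big(\lambda^2-\abs{y-x_0}^2\big)>0.
\end{equation*}
Let $S_\lambda=\{x\in B:u(x)>u_B(x)\}$. Then \eqref{eq.reflect} implies
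\begin{equation*}
\sup_B\,(u-u_B)_+\leq C\abs{S_\lambda}^{2m/n}\big(\sup_Bu\big)^{p-1}\sup_B\,(u-u_B)_+.
\end{equation*}
So $S_\lambda$ is empty as soon as its measure is below a threshold, which is uniform for $\lambda$ bounded away from $\abs{x_0}$.\\

The set of $\lambda\in(0,\abs{x_0})$ with $S_\lambda=\emptyset$ thus contains all small $\lambda$, and it is closed by continuity. It is also open. Indeed, $u_B$ is unbounded near $0^*\in B$ while $u$ is not. If $S_\lambda=\emptyset$, then \eqref{eq.reflect} therefore gives $u_B>u$ almost everywhere on $B$, and $\abs{S_{\lambda'}}\to0$ as $\lambda'\to\lambda$. We conclude that $u\leq u_B$ on every ball $B$ whose closure avoids the origin.\\

Now let $0<\abs{y}<\abs{x}$. The closed half-space of points at least as close to $x$ as to $y$ avoids the origin. Exhausting its interior by balls tangent to its boundary at $\frac12(x+y)$, we find $u(x)\leq u(y)$. By continuity, $u$ is radial and non-increasing. Finally,
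\begin{equation*}
u(x)\geq\int_{B_{\abs{x}}}G(x-y)\,u(y)^p\,dy\geq c\,\abs{x}^{2m}u(x)^p,
\end{equation*}
which is the desired bound since $2m=a(p-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.global} ii)]
By Lemma \ref{lemma.radial}, $u(x)=\abs{x}^{-a}v(-\log\abs{x})$ for some $v\in\cB$. If $v$ tended to zero at $\pm\infty$, then $u$ would be bounded by Lemma \ref{lemma.basic} ii). Hence $v$ is a translate of some $v_\eps$ by Proposition \ref{prop.family}.
\end{proof}


\section{Isolated Singularities}\label{sect.local}

Let $u$ be as in Theorem \ref{thm.local}. By Lemma \ref{lemma.normal}, for $0<r\leq\frac12$ we can write
\begin{equation}\label{eq.split}
u=G*(u^p\mathbf 1_{B_r})+h_r,
\end{equation}
where $h_r$ is smooth and polyharmonic on all of $B_r$. The assumptions of the theorem enter only through the sign of this remainder at the origin.

\begin{lemma}\label{lemma.remainder}
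Under each of the assumptions a), b) and c), we have $h_r(0)>0$ for small $r$.
\end{lemma}

\begin{proof}
As $r$ decreases to zero, $h_r(0)$ increases to
\begin{equation*}
\ell:=h_{1/2}(0)+I,\qquad I:=\int_{B_{1/2}}G(y)\,u(y)^p\,dy\in(0,\infty].
\end{equation*}
We have to show that $\ell>0$. Since $G$ is superharmonic, the average of $G(\cdot-y)$ over a sphere $\partial B_s$ is at most $G(y)$. Averaging \eqref{eq.split} for $r=\frac12$ thus gives $\limsup_{s\to0}\bar u(s)\leq\ell$, which settles case c).\\

In case a), the positive function $f=u^{(n-2)/(n-2m)}$ is superharmonic near the origin, by the conformal transformation law for the scalar curvature. Apply the minimum principle to $f+\eta\abs{x}^{2-n}$ on a small punctured ball and let $\eta\to0$. This shows that $f$ is bounded below by a positive constant, so c) holds.\\

In case b), every ray into the origin has infinite length. By H\"older's inequality,
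\begin{equation*}
\infty=\int_{\Sph^{n-1}}\int_0^{1/2}u(s\theta)^{1/a}\,ds\,d\theta\leq C\,I^{\frac{1}{ap}}\bigg(\int_0^{1/2}s^{-\frac{2m-1}{ap-1}}\,ds\bigg)^{1-\frac{1}{ap}}.
\end{equation*}
The last integral is finite, as $ap=a+2m>2m$. Hence $I=\infty$ and $\ell=\infty$.
\end{proof}

The inequalities \eqref{eq.signs} are not conformally invariant, and we can now arrange them by a change of coordinates.

\begin{lemma}\label{lemma.signs}
There is a ball $B$ with $0\in\partial B$ such that $u_B$ satisfies \eqref{eq.signs} on a punctured neighbourhood of the origin.
\end{lemma}

\begin{proof}
Fix $r$ with $h_r(0)>0$ and a unit vector $e$, and let $B=B_s(se)$ for small $s>0$. By \eqref{eq.split} and \eqref{eq.kelvin}, we have $u_B=G*f+(h_r)_B$ near the origin, where $f\geq0$ is integrable on $\RR^n$. For $1\leq k\leq m-1$, the first term satisfies $(-\Lap)^k(G*f)=((-\Lap)^kG)*f\geq0$. For the second term, we have
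\begin{equation*}
(h_r)_B(sx)=\abs{x-e}^{2m-n}\,h_r\Big(se+s\frac{x-e}{\abs{x-e}^2}\Big)\to h_r(0)\,\abs{x-e}^{2m-n}
\end{equation*}
in $C^{2m}(\overline{B_{1/2}})$ as $s\to0$. Applying $(-\Lap)^k$ to the limit gives a strictly positive function. The same is therefore true of $(h_r)_B$ on $B_{s/2}$ when $s$ is small.
\end{proof}

Theorem \ref{thm.JX} will show that the spherical average of a singular solution solves \eqref{eq.ODE} up to an exponentially small error. The next proposition describes such approximate solutions.

\begin{prop}\label{prop.shadow}
Let $v$ be smooth on a half-line $[t_0,\infty)$, bounded above and below by positive constants, and assume that $Lv=v^p+O(e^{-t})$. Then there are $\eps\in(0,\eps_*]$ and $\tau\in\RR$ such that
\begin{equation*}
v(t)=v_\eps(t+\tau)+O(e^{-\beta t})\qquad\text{as }t\to\infty,
\end{equation*}
where $\beta=\beta(n,m)\in(0,\frac12]$.
\end{prop}

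\begin{proof}
Choose $0<\eps_0<\min\{\inf v,\eps_*\}$. The jet of $v$ is bounded. For any $t_k\to\infty$, a subsequence of $v(t_k+\cdot)$ therefore converges in $C^{2m}_{\mathrm{loc}}$ to an element of $\cB$. By Proposition \ref{prop.family}, the limit is a translate of some $v_\eps$ with $\eps>\eps_0$. It follows that, for all large $t$, we have $v(t)\leq A_0+1$ and the point $(v(t),v'(t))$ lies inside $\Gamma_{\eps_0}$. By Corollary \ref{cor.disc}, for each large integer $k$ there is a function
\begin{equation*}
w_k=v_{\eps_k}(\cdot+\tau_k),\qquad \eps_k\in(\eps_0,\eps_*],
\end{equation*}
with $w_k(k)=v(k)$ and $w_k'(k)=v'(k)$. By Proposition \ref{prop.family}, the number $T^*:=\sup_{\eps_0\leq\eps<\eps_*}T_\eps$ is finite, and we may choose $\tau_k$ so that $k+\tau_k\in[0,T^*]$.

\setcounter{claim}{0}
\begin{claim}\label{claim.close}
We have $\abs{J(v-w_k)}\leq Ce^{-\beta k}$ on $[k-1,k+T^*+1]$, with $C$ independent of $k$.
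\end{claim}
\begin{proof}
On $[\frac k2,\frac{3k}2]$, the difference $z=v-w_k$ has uniformly bounded jet and solves
\begin{equation}\label{eq.inhom}
Lz=qz+O(e^{-k/2}),\qquad 0\leq q\leq A:=p(A_0+1)^{p-1}.
\end{equation}
Let $\tilde z$ solve $L\tilde z=q\tilde z$ with $J\tilde z(k)=Jz(k)$. By Gronwall's inequality, there is $C_1=C_1(n,m)\geq1$ such that
\begin{equation*}
\abs{J\tilde z-Jz}\leq Ce^{-k/2}e^{C_1T}\qquad\text{on }[k-T,k+T],\quad T\leq\tfrac k2.
\end{equation*}
For $T=k/(2C_1)$, the jet of $\tilde z$ is thus uniformly bounded on this interval. Since $\tilde z$ has a double zero at $k$, Proposition \ref{prop.key} gives $\abs{Jz(k)}\leq Ce^{-\delta k/(2C_1)}$. Applying Gronwall's inequality to \eqref{eq.inhom} on an interval of fixed length proves the claim with $\beta=\min\{\frac{\delta}{2C_1},\frac12\}$.
\end{proof}

The minima of $w_k$ and $w_{k+1}$ over $[k,k+T^*]$ are $\eps_k$ and $\eps_{k+1}$. Claim \ref{claim.close} therefore implies $\abs{\eps_{k+1}-\eps_k}\leq Ce^{-\beta k}$. Hence $\eps_k$ converges to some $\eps\in[\eps_0,\eps_*]$, and $\abs{\eps_k-\eps}\leq Ce^{-\beta k}$. By \eqref{eq.planar} and Gronwall's inequality, we have $\abs{J(v_{\eps_k}-v_\eps)}\leq C\abs{\eps_k-\eps}$ on $[0,T^*+1]$. Altogether,
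\begin{equation}\label{eq.piecewise}
\abs{Jv(t)-Jv_\eps(t+\tau_k)}\leq Ce^{-\beta k}\qquad\text{for }t\in[k,k+1].
\end{equation}
If $\eps=\eps_*$, the proof is complete. Otherwise, the phase curve of $v_\eps$ is a smooth embedding of $\RR/T_\eps\ZZ$ by Lemma \ref{lemma.planar}. Comparing the estimates \eqref{eq.piecewise} for $k$ and $k+1$ at the time $t=k+1$, we obtain
\begin{equation*}
\operatorname{dist}(\tau_{k+1}-\tau_k,\,T_\eps\ZZ)\leq Ce^{-\beta k}.
\end{equation*}
So $\tau_k$ converges modulo $T_\eps$ to some $\tau$, at the rate $e^{-\beta k}$. The proposition now follows from \eqref{eq.piecewise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.local}]
By Lemma \ref{lemma.remainder} and \eqref{eq.split}, $u$ is bounded below by a positive constant near the origin. If it is also bounded above, it extends smoothly by Lemma \ref{lemma.normal} and elliptic regularity. We may thus assume that $u$ is unbounded near the origin.\\

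Let $B$ be the ball from Lemma \ref{lemma.signs}. The inversion in $\partial B$ fixes the origin, and
\begin{equation*}
u(x)=\big(1+O(\abs{x})\big)\,u_B(x^*),\qquad \abs{x^*}=\abs{x}\big(1+O(\abs{x})\big).
\end{equation*}
As $\log v_\eps$ is Lipschitz, it suffices to prove \eqref{eq.asymp} for $u_B$. The rescaling $u\mapsto\rho^au(\rho\,\cdot)$ preserves \eqref{eq.PDE} and only shifts $\tau$. We can therefore assume that $u$ itself satisfies \eqref{eq.signs} on $B_1\setminus\{0\}$.\\

Set $v(t):=e^{-at}\,\bar u(e^{-t})$. By Theorem \ref{thm.JX}, $v$ is bounded above and below by positive constants for large $t$, and
\begin{equation}\label{eq.average}
u(x)=\abs{x}^{-a}\,v(-\log\abs{x})\big(1+O(\abs{x})\big).
\end{equation}
Spherical averaging commutes with the Laplacian. Averaging \eqref{eq.PDE} and using \eqref{eq.average}, we find
\begin{equation*}
Lv(t)=e^{-apt}\,\overline{u^p}(e^{-t})=v(t)^p+O(e^{-t}).
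\end{equation*}
Proposition \ref{prop.shadow} and \eqref{eq.average} now give \eqref{eq.asymp}.
\end{proof}


\section{Several Punctures and Closed Quotients}\label{sect.several}

We conclude with the two global situations described in the introduction.

\begin{proof}[Proof of Corollary \ref{cor.sphere}]
For i), project stereographically from a point of $\Sph^n\setminus\Sigma$. Then $g=u^{2/a}\abs{dx}^2$, where $u$ solves \eqref{eq.PDE} on the complement of a finite subset of $\RR^n$. By Lemma \ref{lemma.normal}, $u=G*u^p$, so $u$ is bounded below by a positive constant on every bounded set. Assumption c) of Theorem \ref{thm.local} thus holds at each puncture, and the theorem applies after a translation and rescaling. An end of the form \eqref{eq.asymp} is complete because $v_\eps\geq\eps>0$.\\

For ii), lift $g$ to $\RR\times\Sph^{n-1}$, which we identify with $\RR^n\setminus\{0\}$ via $t=-\log\abs{x}$. This gives a solution $u$ of \eqref{eq.PDE} for which $\abs{x}^au$ is positive and $T$-periodic in $t$. In particular, $u$ is unbounded near the origin. By Theorem \ref{thm.global}, $\abs{x}^au=v_\eps(t+\tau)$, and this function is $T$-periodic only if $\eps=\eps_*$ or $T$ is a multiple of $T_\eps$.
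\end{proof}


\end{document}
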